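\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Closing the Parallel-Complexity Gap in Deterministic Convex Optimization:
Depth Lower Bounds for First-Order and Exact-Value Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

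\begin{abstract}
We ask how many rounds of parallel queries a deterministic algorithm needs to
minimize a nonsmooth convex function in dimension $d$. With one subgradient per
round, $O(d\log(1/\eps))$ rounds suffice. Nemirovski conjectured in 1994 that
polynomially many queries per round bring no substantial improvement, but the
best lower bound known to us has dimension dependence $\widetilde\Omega(\sqrt d)$.
We prove the conjecture for deterministic algorithms at inverse-polynomial
accuracy, with no logarithmic loss: $\Omega(d\log(1/\eps))$ rounds are necessary
even with $\exp(c\sqrt d)$ queries per round. If the oracle returns only exact
function values, then polynomially many queries per round still require
$\widetilde\Omega(d^2\log(1/\eps))$ rounds, which matches Protasov's sequential
method up to logarithmic factors. Both results lift to every convex domain.
\end{abstract}

\section{Introduction}\label{sec:intro}

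An expensive objective can often be evaluated at many points at once. The running
time of an optimization method is then governed by its \emph{depth}, the number of
successive rounds of queries, as long as its \emph{width}, the number of queries
in a round, is affordable. The classical methods for nonsmooth convex
minimization wait for one answer before choosing the next point, and it is natural
to ask whether this waiting is necessary.

Nemirovski~\cite{Nem94} posed this question in the oracle model
of~\cite{NY83}. He conjectured that polynomial width does not substantially
reduce the depth, which would then be nearly linear in the dimension. We answer
the question for deterministic algorithms, under two oracles at opposite ends of
the scale. The \emph{value oracle} returns only the real number $f(x)$. The
\emph{local oracle} returns the germ of $f$ at $x$, and hence the value, all
subgradients, and every higher derivative that exists.

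Concretely, let $B_d$ be the Euclidean unit ball and let $\mathcal F_d$ be the
class of convex $1$-Lipschitz functions on $\R^d$. We denote by
$R_\loc(d,N,\eps)$ and $R_\val(d,N,\eps)$ the least depth at which a deterministic
algorithm of width $N$, using the respective oracle, finds $\widehat x\in B_d$ with
\[
 f(\widehat x)-\min_{B_d}f\le\eps\qquad\text{for every }f\in\mathcal F_d.
\]
The precise definitions are in Section~\ref{sec:model}.

\subsection{Existing bounds and neighboring models}\label{subsec:existing}

At width one, the center-of-gravity method needs $O(d\log(1/\eps))$ rounds and
subgradient descent needs $O(\eps^{-2})$; see~\cite{NY83,Bub15}. For convex
functions from a cube to $[0,1]$, Nemirovski~\cite{Nem94} proved a depth lower
bound of order
\[
 \left(\frac{d}{\log(2Nd)}\right)^{1/3}\log\frac1\eps .
\]
Later work treated randomized algorithms and other
geometries~\cite{BS18,DG20}. Bubeck, Jiang, Lee, Li, and Sidford~\cite{BJLLS19}
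obtained the lower bound $\widetilde\Omega(\min\{\eps^{-2},\sqrt d\})$ on the
Euclidean ball at polynomial width. We know of no better exponent of $d$, for
deterministic or for randomized algorithms. The conjecture that the exponent
should be $1$ is recorded as open by Chakrabarty, Graur, Jiang, and
Sidford~\cite[Section~1.3]{CGJS22}. Their nearly linear depth bound for submodular
minimization needs exponentially small accuracy, so it does not decide the
conjecture.

Randomization does accelerate parallel optimization at moderate accuracy.
Randomized smoothing gives depth $O(d^{1/4}/\eps)$~\cite{DBW12}, which was improved
to $\widetilde O(d^{1/3}\eps^{-2/3})$ in~\cite{BJLLS19}. The lower bounds above do
not exclude a deterministic counterpart of these methods.

For the value oracle, Protasov's method~\cite{Pro96} makes
$O(d^2\log d\,\log(1/\eps))$ sequential evaluations. Kerger~\cite{Ker26} recently
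showed that $\Omega(d^2/\log d)$ evaluations are necessary for deterministic
algorithms. Near-quadratic bounds followed for randomized
algorithms~\cite{ZZQL26} and for membership oracles~\cite{Vem26}. These theorems
count queries, and they say nothing about depth once $N\ge d^2$. One might in
fact expect width $O(d)$ to remove a factor of $d$, because finite differences can
be evaluated simultaneously. For randomized algorithms it does: the reduction of
Lee, Sidford, and Vempala~\cite{LSV18} obtains an approximate subgradient from one
batch of evaluations near a random point.

\subsection{Our contribution}\label{subsec:contribution}

We determine the deterministic depth up to a constant factor for the local oracle,
and up to logarithmic factors for the value oracle at polynomial width.

\begin{theorem}\label{thm:main}
There are universal constants $c,C,d_0>0$ with the following property. If
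$d\ge d_0$, $1\le N\le\exp(c\sqrt d)$, and $0<\eps\le1/d$, then
\[
 c\,d\log\frac1\eps\;\le\;R_\loc(d,N,\eps)\;\le\;C\,d\log\frac1\eps
\]
and
\[
 c\,\frac{d^2}{\log^2(Nd)}\log\frac1\eps\;\le\;R_\val(d,N,\eps)
 \;\le\;C\,d^2\log d\,\log\frac1\eps .
\]
\end{theorem}

Both upper bounds are attained at width one. The first statement therefore says
that $\exp(c\sqrt d)$ copies of a first-order oracle save a deterministic
algorithm at most a constant factor. The second says that the near-quadratic cost
of deterministic derivative-free optimization is a bound on rounds, and not only
on evaluations. Corollary~\ref{cor:moderate} treats larger $\eps$ and shows that
the speedups of~\cite{DBW12,BJLLS19} cannot be derandomized.

The ball plays no special role. For a convex body $X\subset\R^d$, define
$R_\loc(X,N,\eps)$ and $R_\val(X,N,\eps)$ for continuous convex objectives
$X\to[0,1]$. When $X$ is a cube, this is Nemirovski's setting.

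\begin{corollary}[Arbitrary domains]\label{cor:domain}
There are universal constants $c,C,d_0>0$ such that, for every convex body
$X\subset\R^d$ with $d\ge d_0$, every $1\le N\le\exp(c\sqrt d)$, and every
$0<\eps\le d^{-2}$, the bounds of Theorem~\ref{thm:main} hold for
$R_\loc(X,N,\eps)$ and $R_\val(X,N,\eps)$.
\end{corollary}

These results concern deterministic algorithms only. We do not settle
Nemirovski's question for randomized algorithms, or at constant accuracy on the
cube.

\subsection{Proof overview}\label{subsec:overview}

The adversary works in phases. A phase lasts one round for the local oracle and
about $d/\log^2(Nd)$ rounds for the value oracle. The adversary keeps a convex body
$D$ of slopes that are still available and a convex body $Z$ of points at which
the objective can still be made small. The argument has four parts.

\begin{enumerate}[label=(\roman*),leftmargin=24pt]
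\item \emph{Hard functions.} The objective is a maximum of affine functions, one
for each query. During a phase the slope of each piece is left undecided inside a
convex cell of $D$. Any choice of one slope per cell reproduces all answers.

\item \emph{A parallel resisting oracle.} The $N$ values of a round are chosen
simultaneously, so that the new cells have equal measure and take little from
the old ones. A round reduces the smallest cell measure by a factor $O(N)$,
wherever the queries are placed.

\item \emph{A common direction.} Cells of large measure all come close to one
random slope. We move every piece toward that slope at the end of the phase. All
pieces are then nonpositive on a constant fraction of $Z$.

\item \emph{A volume potential.} We measure $D$ and $Z$ with dual Gaussian weights,
chosen to maximize a joint potential. This potential falls by a constant factor
per phase, and its $d$th root controls the optimality gap. The gap therefore
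survives for $\Omega(d\log(1/\eps))$ phases.
\end{enumerate}

\subsection{Sources of the ideas and verification}\label{subsec:sources}

The central idea comes from Kerger~\cite{Ker26}. He keeps a convex uncertainty set
for each piece of a max-affine function, arranges that the whole product of these
sets is consistent with the exact answers, and uses their large volume to displace
many pieces in one common direction. Parts (i)--(iii) follow that plan. His
oracle spends a dimension on each informative query, which is unaffordable when a
round contains $d^2$ queries. Ours pays once per round, and it can be restarted
after the slopes are fixed.

Lemma~\ref{lem:insert} is a variant of the theorem on power diagrams with
prescribed cell measures~\cite{AHA98}, with the usual variational proof. The
potential is related to Bobkov's position of maximal Gaussian
measure~\cite{Bob11}. Hiding later pieces by decreasing their offsets is
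classical~\cite{NY83}. This paper was written by an AI model, and its proofs have
not been formally verified.

\section{Oracle model and main results}\label{sec:model}

Logarithms are natural and $\norm{\cdot}$ is the Euclidean norm. A convex body is
a compact convex set with nonempty interior. It is called symmetric if it is
invariant under $x\mapsto-x$.

\begin{definition}[Deterministic parallel complexity]\label{def:model}
A deterministic algorithm of width $N$ and depth $R$ runs for $R$ rounds. In each
round it submits at most $N$ points of $\R^d$, chosen as an arbitrary function of
the answers from earlier rounds. It then outputs a point $\widehat x\in B_d$,
which is an arbitrary function of all answers. The value oracle answers $x$ with
$f(x)$. The local oracle answers with the germ of $f$ at $x$, so two functions
receive the same answer exactly when they agree on a neighborhood of $x$.

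We write $R_\val(d,N,\eps)$ and $R_\loc(d,N,\eps)$ for the least depth that
guarantees $f(\widehat x)-\min_{B_d}f\le\eps$ for all $f\in\mathcal F_d$.
\end{definition}

There are no limits on time, memory, or precision. Queries outside $B_d$ are
allowed, which only strengthens the lower bounds. We use the parameters
\begin{equation}\label{eq:parameters}
 \Lambda:=\log(Nd),\qquad
 r:=\left\lfloor\frac{d}{10^4\Lambda^2}\right\rfloor,\qquad
 \lambda_t:=\frac{e^{-16t/d}}{32\sqrt d}\quad(t\ge0).
\end{equation}

\begin{theorem}[Deterministic lower bound]\label{thm:lower}
Let $d\ge2$ and $N,T\ge1$, and assume $r\ge1$. Consider a deterministic algorithm
of width $N$ that makes either $T$ rounds of local queries or $rT$ rounds of value
queries. There is a function $f\in\mathcal F_d$, a maximum of finitely many affine
functions, such that
\[
 f(0)=\lambda_1,\qquad \min_{B_d}f\le0,\qquad
 f(x)\ge\lambda_T\ \text{ at every point $x$ queried on input $f$.}
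\]
\end{theorem}

Given an algorithm of depth $R$, regard its output as a query in one extra round.
Apply Theorem~\ref{thm:lower} with $T=R+1$ for the local oracle, and with
$T=\lfloor R/r\rfloor+1$ for the value oracle. The error is at least $\lambda_T$.
Hence, whenever $r\ge1$,
\begin{equation}\label{eq:explicit}
 R_\loc(d,N,\eps)\ge\frac d{16}\log\frac1{32\eps\sqrt d}-1,\qquad
 R_\val(d,N,\eps)\ge r\left(\frac d{16}\log\frac1{32\eps\sqrt d}-1\right).
\end{equation}

\paragraph{Known upper bounds.}
Let $f$ be continuous and convex on a known convex body in $\R^d$, and let
$0<\delta<1/2$. The center-of-gravity method achieves error
$\delta(\max f-\min f)$ with $O(d\log(1/\delta))$ sequential first-order
queries~\cite[Theorem~2.1]{Bub15}. Protasov's method achieves the same error with
$O(d^2\log d\,\log(1/\delta))$ sequential value queries~\cite{Pro96}. On
$\mathcal F_d$, projected subgradient descent achieves error $\eps$ with
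$O(\eps^{-2})$ first-order queries~\cite[Theorem~3.2]{Bub15}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds follow from the first two methods, since $f$ varies by at most
$2$ on $B_d$. If $c\le1/200$ and $d$ is large, then $\Lambda\le\sqrt d/100$. Thus
$r\ge1$, and $r\ge d/(2\cdot10^4\Lambda^2)$. For $\eps\le1/d$ and $d\ge2^{20}$ we
have $1/(32\eps\sqrt d)\ge\eps^{-1/2}/32\ge\eps^{-1/4}$. The lower bounds now follow
from~\eqref{eq:explicit}.
\end{proof}

\begin{corollary}[Moderate accuracy]\label{cor:moderate}
Let $\eps\ge1/(100\sqrt d)$ and $k:=\lfloor(100\eps)^{-2}\rfloor$. If $k\ge2$ and
$\log(Nk)\le\sqrt k/100$, then $R_\loc(d,N,\eps)=\Theta(\eps^{-2})$.
\end{corollary}

\begin{proof}
We have $k\le d$. An algorithm in dimension $d$ can be run on functions of the
first $k$ coordinates, with its queries and output projected to $\R^k$. Hence
$R_\loc(d,N,\eps)\ge R_\loc(k,N,\eps)$. Since $32\eps\sqrt k\le0.32<1/e$,
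inequality~\eqref{eq:explicit} in dimension $k$ gives depth at least $k/16-1$.
Subgradient descent gives the upper bound.
\end{proof}

For polynomial width, the hypothesis holds when
$1/(100\sqrt d)\le\eps\le c/\log d$, where $c>0$ depends on the degree of the
polynomial. At $\eps=1/(100\sqrt d)$ the deterministic depth is thus $\Theta(d)$,
while the randomized depth is $\widetilde O(d^{2/3})$ by~\cite{BJLLS19}.

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:proof}

The four subsections correspond to the four parts of the overview, except that the
potential is introduced together with the common direction. The assumptions
$d\ge2$ and $r\ge1$ give $d\ge10^4\log^2d$, so $d\ge10^5$ throughout.

\subsection{The hard function class and its uncertainty sets}\label{subsec:cells}

Let $D\subseteq B_d$ be a convex body. Let $P\subset\R^d$ be a finite set
containing $0$, with a real number $y_p$ attached to each $p\in P$. The
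\emph{cell} of $p$ is the compact convex set
\begin{equation}\label{eq:cell}
 W_p:=\{g\in D:\ y_p+\ip g{q-p}\le y_q\ \text{ for all }q\in P\}.
\end{equation}
Equivalently, $g\in W_p$ when $p$ maximizes $\ip gq-y_q$ over $q\in P$. The cells
therefore cover $D$, and any two of them meet inside a hyperplane.

\begin{lemma}[Product consistency]\label{lem:product}
Choose any $g_p\in W_p$ for each $p\in P$, and put
\[
 \ell_p(x):=y_p+\ip{g_p}{x-p},\qquad G:=\max_{p\in P}\ell_p .
\]
Then $G\in\mathcal F_d$, and the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=24pt]
\item $G(q)=y_q$ for every $q\in P$.
\item $\ell_p(x)\le y_0+\ip{g_p}x$ for every $p\in P$ and $x\in\R^d$.
\item $y_q\ge y_0+\ip gq$ for every $q\in P$ and $g\in W_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All slopes lie in $B_d$, so $G$ is convex and $1$-Lipschitz.
By~\eqref{eq:cell}, $\ell_p(q)\le y_q$, with equality for $p=q$. This is (i).
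Taking $q=0$ gives $\ell_p(0)\le y_0$, which is (ii). Statement (iii) is the
definition of $W_0$.
\end{proof}

\subsection{Construction of adversarial oracle responses}\label{subsec:responses}

Let $\mu$ be an absolutely continuous probability measure on $D$. The next lemma
assigns values to an entire batch of queries. It requires no separation between
the points, so it also covers finite differences at arbitrarily small scales.

\begin{lemma}[Simultaneous insertion]\label{lem:insert}
Let $Q\subset\R^d\setminus P$ be finite and nonempty, and let $0<v<1/|Q|$. There
are values $(y_q)_{q\in Q}$ such that, for the enlarged set $P\cup Q$, each
$q\in Q$ has a cell of measure exactly $v$. The cells of the points of $P$ can only
shrink, and their total loss of measure is $|Q|v$.
\end{lemma}

\begin{proof}
Put $\varphi(g):=\max_{p\in P}(\ip gp-y_p)$. For $y\in\R^Q$, define
\[
 J(y):=\int_D\max\Bigl\{\varphi(g),\ \max_{q\in Q}(\ip gq-y_q)\Bigr\}\,d\mu(g)
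 +v\sum_{q\in Q}y_q .
\]
Let $b:=\max\{0,\max_q(-y_q)\}$. Since $D$ is bounded, the integrand is at least
$b-C'$ for a constant $C'$ independent of $y$. Therefore
\[
 J(y)\ge(1-v|Q|)\,b+v\sum_{q\in Q}\max\{y_q,0\}-C' .
\]
The continuous function $J$ is thus coercive and has a minimizer.

For fixed $y$ and $\mu$-almost every $g$, a single point of $P\cup Q$ attains the
maximum in the integrand. Dominated convergence gives
$\partial J/\partial y_q=v-\mu(W_q)$, which vanishes at the minimizer. The old cells
shrink because~\eqref{eq:cell} acquires new constraints. Their total loss is
$|Q|v$ because the cells partition $D$ up to null sets.
\end{proof}

\subsubsection{The update rule}\label{subsubsec:update}

A \emph{phase} consists of at most $r$ rounds. It is specified by a symmetric
convex body $D\subseteq B_d$, a symmetric absolutely continuous probability measure
$\mu$ on $D$, and a level $\lambda$.

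The phase starts with $P=\{0\}$ and $y_0=\lambda$, so that $W_0=D$. In its $i$th
round, let $Q$ be the set of queried points that are not yet in $P$. If
$Q\ne\emptyset$, assign their values by Lemma~\ref{lem:insert} with
\[
 v=v_i:=(8N)^{-i},
\]
and add them to $P$. A value is never changed during the phase.

\begin{proposition}[One-phase bounds]\label{prop:phase}
At the end of a phase, $|P|\le2Nd$ and
\[
 \mu(W_p)\ge e^{-r\Lambda}\quad(p\in P),\qquad
 \mu\bigl(W_0\cap(-W_0)\bigr)\ge\frac57 .
\]
\end{proposition}

\begin{proof}
We have $|P|\le1+rN\le2Nd$. Put $v_0:=1$. The cell $W_0$ starts with measure $v_0$,
and a cell created in round $i$ starts with measure $v_i$. For $i\ge0$, the rounds
after the $i$th remove from it at most
\[
 N\sum_{j>i}v_j\le\frac{N}{8N-1}\,v_i\le\frac{v_i}7 .
\]
Every cell thus ends with measure at least
$\frac67(8N)^{-r}\ge(10N)^{-r}\ge e^{-r\Lambda}$. Also $\mu(W_0)\ge6/7$, and the
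symmetry of $\mu$ gives the last claim.
\end{proof}

\subsection{Volume behavior}\label{subsec:potential}

We now choose $\mu$. Let $D\subseteq B_d$ be a symmetric convex body and let
$Z\subseteq B_d$ be any convex body. For an invertible matrix $A$ and $s>0$, put
\begin{equation}\label{eq:potential}
 \Psi_{D,Z}(A,s):=s^{-d/2}
 \int_De^{-\norm{Ag}^2/2}\,dg\,
 \int_Ze^{-\norm{A^{-\top}z}^2/(2s^2)}\,dz,
 \qquad
 V(D,Z):=\sup_{A,s}\Psi_{D,Z}(A,s).
\end{equation}

\begin{lemma}[Size of the potential]\label{lem:size}
The supremum in~\eqref{eq:potential} is attained. Moreover,
\[
 \Psi_{D,Z}(A,s)\le(2\pi)^ds^{d/2},\qquad
 V(B_d,B_d)\ge e^{-1}(2\pi)^d(4d)^{-d/2}.
\]
\end{lemma}

\begin{proof}
The function $\Psi_{D,Z}$ is positive and continuous, and it depends on $A$ only
through $A^\top A$. We may therefore take $A$ positive definite, with eigenvalues
$a_1,\dots,a_d$. In an orthonormal eigenbasis, both bodies lie in $[-1,1]^d$. Since
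$\int_{-1}^1e^{-a^2u^2/2}\,du\le3\min\{1,1/a\}$, we obtain
\[
 \Psi_{D,Z}(A,s)\le9^d\prod_{i=1}^d\psi(a_i,s),\qquad
 \psi(a,s):=s^{-1/2}\min\{1,1/a\}\min\{1,as\}.
\]
Here $\psi(a,s)\le\min\{s^{1/2},s^{-1/2}\}\le1$. If $\Psi_{D,Z}(A,s)\ge\delta>0$,
then $\psi(a_i,s)\ge9^{-d}\delta$ for every $i$. This confines $s$, and then each
$a_i$, to a compact subset of $(0,\infty)$. Hence the supremum is attained.

Extending both integrals to $\R^d$ bounds them by $(2\pi)^{d/2}/|\det A|$ and
$(2\pi)^{d/2}s^d|\det A|$, respectively. This proves the first inequality.

For the second, take $A=2\sqrt d\,I$ and $s=1/(4d)$. Each integral then equals
$(2\pi)^{d/2}(4d)^{-d/2}$ times the probability that a standard Gaussian vector has
squared norm at most $4d$. That probability is at least $3/4$ by Markov's
inequality, and $9/16>e^{-1}$.
\end{proof}

Fix a maximizer $(A,s)$. Let $\mu$ on $D$ and $\nu$ on $Z$ be the probability
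measures whose densities are proportional to the two integrands
in~\eqref{eq:potential}. The measure $\mu$ is symmetric. For independent $g\sim\mu$
and $z\sim\nu$, set
\begin{equation}\label{eq:normalized}
 \xi:=Ag,\qquad\zeta:=s^{-1}A^{-\top}z,\qquad\text{so that}\qquad
 \ip gz=s\ip\xi\zeta .
\end{equation}
Each of $\xi$ and $\zeta$ is a standard Gaussian vector conditioned on a convex body.

By Caffarelli's contraction theorem~\cite{Caf00}, any such vector $X$ has the law
of a $1$-Lipschitz image of a standard Gaussian vector. The Gaussian Poincar\'e and
concentration inequalities~\cite{Led01} then give, for every $1$-Lipschitz
$h:\R^d\to\R$ and every $u\ge0$,
\begin{equation}\label{eq:concentration}
 \operatorname{Var}h(X)\le1,\qquad
 \Prob\bigl[h(X)\ge\E h(X)+u\bigr]\le e^{-u^2/2}.
\end{equation}
Applying the tail bound to $h$ and $-h$ and integrating yields
\begin{equation}\label{eq:fourth}
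 \E\bigl(h(X)-\E h(X)\bigr)^4\le\int_0^\infty8u^3e^{-u^2/2}\,du=16 .
\end{equation}

\begin{lemma}[Balanced moments]\label{lem:balanced}
There is a matrix $M$ such that
\[
 \E\,\xi\xi^\top=\E\,\zeta\zeta^\top=M,\qquad \tr M=\frac d2,\qquad M\preceq I .
\]
Furthermore, $\Prob[\ip\xi\zeta\le-\sqrt d/4]\ge1/1000$.
\end{lemma}

\begin{proof}
The domains are bounded, so we may differentiate under the integrals. For a
symmetric matrix $H$, maximality gives
\[
 0=\frac{d}{du}\Big|_{u=0}\log\Psi_{D,Z}(e^{uH}A,s)
  =-\E\,\xi^\top H\xi+\E\,\zeta^\top H\zeta .
\]
Hence the two second-moment matrices agree. Similarly,
\[
 0=\frac{d}{du}\Big|_{u=0}\log\Psi_{D,Z}(A,e^us)=-\frac d2+\E\norm\zeta^2 ,
\]
which gives the trace. Since $\xi$ is symmetric, $M$ is its covariance matrix. The
variance bound in~\eqref{eq:concentration}, applied to linear functions, gives
$M\preceq I$.

Let $Y:=\ip\xi\zeta$. This random variable is symmetric, and
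\[
 \E Y^2=\tr M^2\ge\frac{(\tr M)^2}{d}=\frac d4 .
\]
Conditioning on $\zeta$ and using~\eqref{eq:fourth} for $\xi$ gives
$\E Y^4\le16\,\E\norm\zeta^4$. Applying~\eqref{eq:fourth} to $\norm\zeta$ gives
\[
 \bigl(\E\norm\zeta^4\bigr)^{1/4}\le\E\norm\zeta+2\le\sqrt{d/2}+2\le\sqrt d .
\]
Thus $\E Y^4\le16d^2$. By the Paley--Zygmund inequality,
\[
 \Prob\Bigl[Y^2\ge\frac d{16}\Bigr]
 \ge\Prob\Bigl[Y^2\ge\frac14\E Y^2\Bigr]
 \ge\frac9{16}\cdot\frac{(d/4)^2}{16d^2}=\frac9{4096}.
\]
By symmetry, the negative tail has probability at least $9/8192>1/1000$.
\end{proof}

The bound $M\preceq I$ controls the uncentered second moment of $\zeta$, although
$Z$ may lie far from the origin. We optimize over $A$ in order to obtain this bound.

\subsubsection{A common direction for all cells}\label{subsubsec:direction}

\begin{lemma}[Simultaneous descent]\label{lem:direction}
Let $W_1,\dots,W_n\subseteq D$ be compact sets with $n\le2Nd$ and
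$\mu(W_i)\ge e^{-r\Lambda}$. There are slopes $g_i\in W_i$ such that
\[
 \nu\Bigl\{z:\ \ip{g_i}z\le-\frac{s\sqrt d}8\ \text{ for all }i\Bigr\}
 \ge\frac1{2000}.
\]
\end{lemma}

\begin{proof}
Put $u:=2\sqrt\Lambda$ and $\rho:=4\sqrt{r\Lambda}$. Since $d\ge10^5$ and
$r\le d/(10^4\Lambda^2)$,
\begin{equation}\label{eq:budgets}
 ne^{-u^2/2}\le\frac2{Nd}\le\frac1{4000},\qquad
 \rho(1+u)\le12\Lambda\sqrt r\le\frac{\sqrt d}8 .
\end{equation}

Let $h_i:=\dist(\cdot,AW_i)$. This function is $1$-Lipschitz, and $h_i(\xi)=0$ with
probability at least $e^{-r\Lambda}$. Applying~\eqref{eq:concentration} to $-h_i$
gives
\[
 e^{-r\Lambda}\le e^{-(\E h_i(\xi))^2/2},\qquad\text{that is,}\qquad
 \E h_i(\xi)\le\sqrt{2r\Lambda}.
\]
Call a vector $\gamma$ \emph{good} if $h_i(\gamma)\le\rho$ for all $i$. Since
$\sqrt{2r\Lambda}+u\le\rho$, inequalities~\eqref{eq:concentration}
and~\eqref{eq:budgets} show that $\xi$ is good except with probability $1/4000$. By
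Lemma~\ref{lem:balanced} and Fubini's theorem, some good $\gamma$ satisfies
\begin{equation}\label{eq:gamma}
 \Prob\bigl[\ip\gamma\zeta\le-\sqrt d/4\bigr]
 \ge\frac1{1000}-\frac1{4000}=\frac3{4000}.
\end{equation}

Choose $g_i\in W_i$ such that $e_i:=Ag_i-\gamma$ has norm at most $\rho$. As
$M\preceq I$,
\[
 |\E\ip{e_i}\zeta|\le(e_i^\top Me_i)^{1/2}\le\rho .
\]
Now use~\eqref{eq:concentration} for $\zeta$, together with~\eqref{eq:budgets}.
Except with probability $1/4000$, we have
$\ip{e_i}\zeta\le\rho(1+u)\le\sqrt d/8$ for all $i$. Combining this
with~\eqref{eq:gamma}, we find that with probability at least $1/2000$,
\[
 \ip{Ag_i}\zeta=\ip\gamma\zeta+\ip{e_i}\zeta\le-\frac{\sqrt d}8
 \qquad\text{for all }i.
\]
The claim follows from~\eqref{eq:normalized}.
\end{proof}

\subsection{Chaining the phases and completion of the proof}\label{subsec:completion}

Fix the algorithm, and divide its rounds into $T$ phases. Each phase has one round
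for the local oracle and $r$ rounds for the value oracle. We construct functions
$F_t$, symmetric convex bodies $D_t\subseteq B_d$, and convex bodies
$Z_t\subseteq B_d$, starting from
\[
 F_0\equiv-\infty,\qquad D_0=Z_0=B_d .
\]
For $t\ge1$, the function $F_t$ is a maximum of finitely many affine functions with
slopes in $B_d$. After phase $t$, we maintain the following invariants.
\begin{enumerate}[label=(I\arabic*),leftmargin=32pt]
\item Every answer given so far is the oracle's answer for $F_t$.
\item Every point $x$ queried so far satisfies $F_t(x)\ge\lambda_t+\ip gx$ for all
$g\in D_t$.
\item $F_t\le0$ on $Z_t$.
\item $V(D_t,Z_t)\ge e^{-8t-1}(2\pi)^d(4d)^{-d/2}$.
\end{enumerate}
They hold for $t=0$, the last one by Lemma~\ref{lem:size}. Assume that they hold
after phase $t-1$.

\paragraph{Running phase $t$.}
Take a maximizer $(A,s)$ for the pair $(D_{t-1},Z_{t-1})$, with its measures $\mu$
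and $\nu$. By (I4) and Lemma~\ref{lem:size}, $s^{d/2}\ge e^{-8t}(4d)^{-d/2}$. Hence
\begin{equation}\label{eq:margin}
 \frac{s\sqrt d}8\ge\frac{e^{-16t/d}}{32\sqrt d}=\lambda_t .
\end{equation}
Run the update rule of Section~\ref{subsubsec:update} with body $D_{t-1}$, measure
$\mu$, and level $\lambda_t$. For the value oracle, answer each query $p$, in its
own round, with
\begin{equation}\label{eq:answer}
 \max\{F_{t-1}(p),\,y_p\}.
\end{equation}

Once the last round of the phase has been submitted, the cells satisfy the
hypotheses of Lemma~\ref{lem:direction}, by Proposition~\ref{prop:phase}. Let
$g_p\in W_p$ be the slopes supplied by that lemma. Define $\ell_p$ and $G$ as in
Lemma~\ref{lem:product}, and set
\begin{gather*}
 F_t:=\max\{F_{t-1},G\},\qquad D_t:=W_0\cap(-W_0),\\
 Z_t:=\{z\in Z_{t-1}:\ \ip{g_p}z\le-\lambda_t\text{ for all }p\in P\}.
\end{gather*}
For the local oracle the phase has a single round, so $F_t$ is constructed before
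any answer is due. Answer that round with the germs of $F_t$.

\paragraph{Consistency.}
Let $x$ be a query from an earlier phase. By Lemma~\ref{lem:product}(ii), the
inequality $\lambda_t<\lambda_{t-1}$, and (I2) with $g_p\in D_{t-1}$,
\[
 \ell_p(x)\le\lambda_t+\ip{g_p}x<\lambda_{t-1}+\ip{g_p}x\le F_{t-1}(x)
 \qquad(p\in P).
\]
Thus $F_t=F_{t-1}$ on a neighborhood of $x$, and the earlier answer remains correct
for either oracle. For a query $p$ of phase $t$, Lemma~\ref{lem:product}(i) shows
that~\eqref{eq:answer} equals $F_t(p)$. The local answers of phase $t$ are correct
by definition. This proves (I1).

For earlier queries, (I2) persists because $F_t\ge F_{t-1}$,
$D_t\subseteq D_{t-1}$, and $\lambda_t<\lambda_{t-1}$. For a query $p$ of phase $t$
and $g\in D_t\subseteq W_0$, Lemma~\ref{lem:product}(iii) gives
$F_t(p)\ge y_p\ge\lambda_t+\ip gp$.

\paragraph{Surviving targets.}
If $z\in Z_t$, then $F_{t-1}(z)\le0$, and
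$\ell_p(z)\le\lambda_t+\ip{g_p}z\le0$ for all $p\in P$. This proves (I3).

Proposition~\ref{prop:phase} gives $\mu(D_t)\ge5/7$. Lemma~\ref{lem:direction}
and~\eqref{eq:margin} give $\nu(Z_t)\ge1/2000$. In particular, the compact convex
sets $D_t$ and $Z_t$ have nonempty interior. Evaluating the new potential at the
old maximizer, we get
\[
 V(D_t,Z_t)\ge\Psi_{D_t,Z_t}(A,s)
 =\mu(D_t)\,\nu(Z_t)\,V(D_{t-1},Z_{t-1})
 \ge\frac{V(D_{t-1},Z_{t-1})}{2800}.
\]
Since $2800<e^8$, this proves (I4) and completes the induction.

\paragraph{Conclusion.}
Let $f:=F_T\in\mathcal F_d$. By (I1) and determinism, the algorithm run on the fixed
function $f$ makes exactly the queries above. Since $0\in D_T$, (I2) gives
$f(x)\ge\lambda_T$ at each of them. Since $Z_T$ is a nonempty subset of $B_d$, (I3)
gives $\min_{B_d}f\le0$. Finally, the function $G$ of phase $t$ takes the value
$\lambda_t$ at the origin, so $f(0)=\max_{1\le t\le T}\lambda_t=\lambda_1$. This
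proves Theorem~\ref{thm:lower}.\qed

\section{Lifting to Arbitrary Convex Domains}\label{sec:domain}

Let $X\subset\R^d$ be a known convex body. In this section the objective is a
continuous convex function $h:X\to[0,1]$, and all queries and the output lie in
$X$. The local oracle returns the germ of $h$ relative to $X$. The quantities
$R_\loc(X,N,\eps)$ and $R_\val(X,N,\eps)$ are the least depths that guarantee
$h(\widehat x)-\min_Xh\le\eps$. They do not change under invertible affine maps
of $X$.

\begin{proof}[Proof of Corollary~\ref{cor:domain}]
The upper bounds are those recalled in Section~\ref{sec:model}. For the lower
bounds, John's theorem~\cite{Joh48} lets us assume that
$B_d\subseteq X\subseteq dB_d$. For $f\in\mathcal F_d$ with $f(0)=\lambda_1$, define
\[
 h_f(x):=\frac12+\frac{f(x)-\lambda_1}{2d}\qquad(x\in X).
\]
Since $|f(x)-\lambda_1|\le\norm x\le d$, the function $h_f$ maps $X$ into $[0,1]$.
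For either oracle, the answer for $h_f$ is determined by the answer for $f$ at the
same point.

Take an algorithm for $X$ of depth $R$, and append its output $\widehat x$ as a final
query. Put $T=R+1$ for the local oracle and $T=\lfloor R/r\rfloor+1$ for the value
oracle. Theorem~\ref{thm:lower} allows queries anywhere in $\R^d$, so it supplies an
$f$ with $f(\widehat x)\ge\lambda_T$ and $\min_Xf\le\min_{B_d}f\le0$. The error on
$h_f$ is at least $\lambda_T/(2d)$. Accuracy $\eps$ therefore requires
\[
 T\ge\frac d{16}\log\frac1{64\eps d^{3/2}} .
\]
If $\eps\le d^{-2}$ and $d\ge2^{24}$, the argument of the logarithm is at least
$\eps^{-1/4}/64\ge\eps^{-1/8}$. Hence $T\ge\frac d{128}\log(1/\eps)$. Both lower
bounds follow, with $r$ estimated as in the proof of Theorem~\ref{thm:main}.
\end{proof}

\section{Discussion}\label{sec:discussion}

For deterministic nonsmooth convex optimization at inverse-polynomial accuracy,
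polynomial width is of almost no use. It saves at most a constant factor with
first-order information, and at most logarithmic factors with function values.
The hard objectives are polyhedral, and the algorithms have exact arithmetic and
unlimited computation. The obstruction is therefore one of information.

The proof keeps all pieces of a phase undecided at once. A round of $N$ queries
costs each uncertainty set only $O(\log(2N))$ in logarithmic measure, and
concentration keeps these sets close to a common slope long after they have
become disjoint. The loss per phase is constant because all new pieces cut the
target set in nearly the same direction.

Several questions are left open. Our adversary chooses the slopes after seeing the
queries, so it gives no bound for randomized algorithms. The comparison after
Corollary~\ref{cor:moderate} shows that this restriction is real at accuracy
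$\Theta(d^{-1/2})$, but we do not know the randomized depth at higher accuracy. We
also do not determine the deterministic depth on the cube at constant accuracy.
For the value oracle at polynomial width, the bounds of Theorem~\ref{thm:main}
differ by a factor of order $\log^3d$. Finally, we do not know whether width
$\exp(\Theta(\sqrt d))$ is the true threshold at which parallel first-order queries
begin to help.

\begin{thebibliography}{99}

\bibitem{AHA98}
F.~Aurenhammer, F.~Hoffmann, and B.~Aronov.
Minkowski-type theorems and least-squares clustering.
\emph{Algorithmica} 20 (1998), 61--76.

\bibitem{BS18}
E.~Balkanski and Y.~Singer.
Parallelization does not accelerate convex optimization: adaptivity lower bounds
for non-smooth convex minimization. arXiv:1808.03880, 2018.

\bibitem{Bob11}
S.~G.~Bobkov.
On Milman's ellipsoids and $M$-position of convex bodies.
\emph{Contemporary Mathematics} 545 (2011), 23--33.

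\bibitem{Bub15}
S.~Bubeck.
Convex optimization: algorithms and complexity.
\emph{Foundations and Trends in Machine Learning} 8 (2015), 231--357.

\bibitem{BJLLS19}
S.~Bubeck, Q.~Jiang, Y.~T.~Lee, Y.~Li, and A.~Sidford.
Complexity of highly parallel non-smooth convex optimization.
In \emph{NeurIPS}, 2019.

\bibitem{Caf00}
L.~A.~Caffarelli.
Monotonicity properties of optimal transportation and the FKG and related
inequalities. \emph{Communications in Mathematical Physics} 214 (2000), 547--563.

\bibitem{CGJS22}
D.~Chakrabarty, A.~Graur, H.~Jiang, and A.~Sidford.
Improved lower bounds for submodular function minimization.
In \emph{FOCS}, 2022. arXiv:2207.04342.

\bibitem{DG20}
J.~Diakonikolas and C.~Guzm\'an.
Lower bounds for parallel and randomized convex optimization.
\emph{Journal of Machine Learning Research} 21(5) (2020), 1--31.

\bibitem{DBW12}
J.~C.~Duchi, P.~L.~Bartlett, and M.~J.~Wainwright.
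Randomized smoothing for stochastic optimization.
\emph{SIAM Journal on Optimization} 22 (2012), 674--701.

\bibitem{Joh48}
F.~John.
Extremum problems with inequalities as subsidiary conditions.
In \emph{Studies and Essays Presented to R.~Courant}, Interscience, 1948, 187--204.

\bibitem{Ker26}
P.~Kerger.
Closing the oracle-complexity gap in derivative-free convex optimization: a
near-quadratic lower bound from exact function values. arXiv:2607.13335, 2026.

\bibitem{Led01}
M.~Ledoux.
\emph{The Concentration of Measure Phenomenon}.
American Mathematical Society, 2001.

\bibitem{LSV18}
Y.~T.~Lee, A.~Sidford, and S.~S.~Vempala.
Efficient convex optimization with membership oracles. In \emph{COLT}, 2018.

\bibitem{Nem94}
A.~Nemirovski.
On parallel complexity of nonsmooth convex optimization.
\emph{Journal of Complexity} 10 (1994), 451--463.

\bibitem{NY83}
A.~S.~Nemirovski and D.~B.~Yudin.
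\emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.

\bibitem{Pro96}
V.~Yu.~Protasov.
Algorithms for approximate calculation of the minimum of a convex function from
its values. \emph{Mathematical Notes} 59 (1996), 69--74.

\bibitem{Vem26}
S.~S.~Vempala.
A nearly quadratic lower bound for linear optimization over convex bodies in the
membership oracle model. arXiv:2609.30215, 2026.

\bibitem{ZZQL26}
H.~Zhang, C.~Zhang, Z.~Qi, and Z.~Lin.
Near-optimal lower bounds for randomized algorithms in exact value zeroth-order
convex optimization. arXiv:2607.16558, 2026.

\end{thebibliography}

\end{document}
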